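\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\bgl}{\mathrm{bgl}_1}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}
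\newtheorem{ntn}[equation]{Notation}
\newtheorem{obs}[equation]{Observation}
\newtheorem{rmk}[equation]{Remark}

\title{On norms and spectrum maps from $K$-theory\\ to the units of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\E_\infty$-map into the $p$-complete sphere automatically respects Hill--Hopkins--Ravenel norms. We use this constraint to determine all spectrum maps from $bu$ to $\bgl$ of the $p$-complete sphere. Over the spherical Witt vectors of an algebraically closed field, the connective mapping spectrum is a copy of $ku_p$ generated by the $J$-homomorphism. Over the sphere itself, Galois descent contributes one more copy, generated by an essential infinite loop map that is null as a map of spaces. This gives a topological proof of the stable Adams conjecture and classifies its solutions. The real stable Adams conjecture is false at the prime $2$; we show that it becomes true after adjoining a cube root of unity. As a consequence we obtain $C_2$-$\E_\infty$ Adams operations on Real bordism over that extension.
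\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}
Every $\E_\infty$-ring $R$ has a Tate-valued Frobenius $R\to R^{tC_p}$. Yang \cite{Yang} showed that a $C_p$-$\E_\infty$ structure on an $\E_\infty$-ring in genuine $C_p$-spectra is the same as an equivariant lift of a twisted form of this map to the geometric fixed points. In particular, a Borel ring has exactly one such structure, and every $\E_\infty$-map between Borel rings respects norms. This is usually read as a way to construct normed rings. It is also a restriction on ordinary $\E_\infty$-maps. The restriction is severe for the $p$-complete sphere $\Sph_p$, whose Tate construction is again $\Sph_p$.

We apply it to the map from which complex and Real bordism get their multiplications, the $J$-homomorphism
\[
J\colon bu\longrightarrow \bgl\Sph .
\]
A spectrum map $bu\to\bgl\Sph_p$ is a rule that turns complex vector bundles into $p$-complete spherical fibrations, coherently with respect to direct sums. One would like to know all such rules, and all homotopies between them.

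The stable Adams conjecture is one instance of this question. It asserts that $J\circ\psi^k\simeq J$ as spectrum maps when $k$ is prime to $p$. It was proved using \'etale homotopy theory by Friedlander \cite{Fri} and Bhattacharya--Kitchloo \cite{BK}; see also Clausen's $p$-adic $J$-homomorphisms \cite{Cla}. Madsen \cite{Mad} showed that the analogue for real bundles fails at $p=2$.

After $K(1)$-localizing the target, such maps can be computed with $K$-theory \cite{MST,AHR}. The difficulty is the rest of $\gl\Sph$, the cokernel of $J$, whose homotopy groups are the unknown part of the stable stems. Two earlier results reach this part, both by way of the Segal conjecture. Feshbach \cite{Fes} showed that there are essential maps of spaces $BU\to\operatorname{coker}J$, and that none of them is an infinite loop map. Carmeli \cite{Car} computed the connective spectrum of maps from $H\Z$ to the Picard spectrum of spherical Witt vectors. To our knowledge, the maps out of $bu$ and $bo$ have not been determined before.

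\subsection{Main result}
For a perfect field $\kappa$ of characteristic $p$, let $\Sph_\kappa$ be the spherical Witt vectors of $\kappa$, so that $\Sph_{\F_p}=\Sph_p$. Write $\hom(X,Y)$ for the connective cover of the mapping spectrum. Since $bu=\Sigma^2ku$ is a $ku$-module, so is $\hom(bu,Y)$.

\begin{theorem}[Theorem \ref{thm:main}]
\leavevmode
\begin{enumerate}
\item If $\kappa$ is algebraically closed, then the $J$-homomorphism induces an equivalence
\[
ku_p\xrightarrow{\ \sim\ }\hom(bu,\bgl\Sph_\kappa).
\]
\item The $ku_p$-module $\hom(bu,\bgl\Sph_p)$ is free on two generators: the class $J$ in degree $0$ and a class $\epsilon$ in degree $1$.
\end{enumerate}
\end{theorem}

Part (1) is a self-duality for $K$-theory, in which the pairing sends two bundles to the sphere of their tensor product. The class $\epsilon$ in part (2) comes from the Galois cohomology of $\F_p$. There is also a real version.

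\begin{theorem}[Theorem \ref{thm:real}]
Let $p=2$. If $\kappa$ is algebraically closed, then the real $J$-homomorphism $J_\R$ induces an equivalence $ko_2\simeq\hom(bo,\bgl\Sph_\kappa)$. Moreover
\[
[bo,\bgl\Sph_2]\cong\Z_2\cdot J_\R\oplus\Z/2,
\]
and the element of order two becomes null over $\Sph_{\F_4}$.
\end{theorem}

\subsection{Applications \& Examples}
The first application reduces the stable Adams conjecture to the elementary case of line bundles.

\begin{cor}[Corollary \ref{cor:adams}]
A spectrum map $bu\to\bgl\Sph_p$ is determined up to homotopy by the spherical fibration it defines on $\C P^\infty$. Hence $J\circ\psi^k\simeq J$ for $k$ prime to $p$. The homotopy classes of such homotopies form a torsor under $\Z_p$.
\end{cor}

The ambiguity cannot be seen on underlying spaces, which is consistent with Feshbach's theorem.

\begin{cor}[Corollary \ref{cor:exotic}]
We have $[bu,\gl\Sph_p]\cong\Z_p$, and every element of this group is null as a map of spaces.
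\end{cor}

At the prime $2$, the obstruction found by Madsen turns out to be a Galois cohomology class.

\begin{cor}[Corollaries \ref{cor:realadams} \& \ref{cor:MUR}]
Let $k$ be odd.
\begin{itemize}
\item The real stable Adams conjecture holds over $\Sph_{\F_4}$: we have $J_\R\circ\psi^k\simeq J_\R$ as maps $bo^\wedge_2\to\bgl\Sph_{\F_4}$.
\item The ring $(MU_\R\otimes\Sph_{\F_4})^\wedge_2$ has a $C_2$-$\E_\infty$ automorphism that acts by $k^n$ on the underlying $\pi_{2n}$.
\end{itemize}
\end{cor}

\begin{rmk}
Quinn and Zhu \cite{QZ} constructed Adams operations on $(MU_\R)_{(2)}$ as $\E_\rho$-maps, without any extension of scalars. We do not decide whether $C_2$-$\E_\infty$ Adams operations exist before passing to $\F_4$.
\end{rmk}

\subsection{Outline}
The proof plays periodicity against connectivity. Carmeli's argument shows that $\map(ku,\gl\Sph_p)$ is $2$-periodic in nonnegative degrees, up to torsion prime to $p$, so only two homotopy groups need to be found. The rank filtration of $ku$ expresses these through the stable cohomotopy of Heisenberg groups. The norm allows us to discard a large summand of each layer. By the Segal conjecture, what remains is a sum of suspension spectra, and its Steinberg part is highly connected. Only the first two layers contribute at odd primes, and the first three at $p=2$.

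In \S\ref{sec:background} we recall the Frobenius on units and the rank filtration. In \S\ref{sec:prim} we construct the summand we keep, and show that it contains every map out of $ku$. In \S\ref{sec:comp} we compute the layers and prove the main theorem. The applications are in \S\ref{sec:app}.

\subsection{Background, Notation, \& Conventions}
We work with $\infty$-categories. The mapping spectrum is $\map(X,Y)$, and $\hom(X,Y)=\tau_{\geq0}\map(X,Y)$. We put $bu=\tau_{\ge2}ku$ and $bo=\tau_{\geq1}ko$, and $\beta\in\pi_2ku$ is the Bott class. The circle group is $\T$, and $C_p\subset\T$. For a space $X$ we often write $X_+$ for $\Sigma^\infty_+X$. The Witt vector Frobenius of $\Sph_\kappa$ is $F$.

\section{Background}\label{sec:background}

\subsection{Norms and the Frobenius on units}

\begin{ntn}
Let $g_\kappa$ be the $p$-completion of $\gl\Sph_\kappa$. Since $\kappa^\times$ is uniquely $p$-divisible, we have $\gl\Sph_\kappa\simeq g_\kappa\oplus H\kappa^\times$, and $\pi_0g_\kappa=1+pW(\kappa)$. Put
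\[
M_\kappa=\map(ku,g_\kappa).
\]
This is a $p$-complete $ku$-module, and $\pi_i\hom(bu,\bgl\Sph_\kappa)=\pi_{i+1}M_\kappa$ for $i\geq0$. In particular $J\in\pi_1M_\kappa$. We drop the subscript when $\kappa$ is fixed.
\end{ntn}

\begin{recollection}[Segal conjecture]\label{rec:segal}
For a finite $p$-group $K$, the map from the genuine to the homotopy fixed points of the $K$-equivariant sphere is a $p$-adic equivalence \cite{Carl}. For $K=C_p$ this says that $\Sph_p\to\Sph_p^{tC_p}$ is an equivalence. The canonical map $\Sph_\kappa\to\Sph_\kappa^{tC_p}$ is also an equivalence, and it identifies the Tate-valued Frobenius of $\Sph_\kappa$ with $F$ \cite{Yuan,Car}.
\end{recollection}

For any spectrum $X$, let $N\colon X\to X^{BC_p}$ be the diagonal $X\to(X^{\oplus p})^{hC_p}$ followed by the sum. This map is natural in $X$. Its adjoint $\tr\colon X\otimes BC_{p+}\to X$ is the transfer $BC_{p+}\to\Sph$ tensored with $X$. For $X=\gl R$, it is the multiplicative norm of the Borel $C_p$-$\E_\infty$-ring attached to $R$.

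\begin{lemma}\label{lem:Phi}
The ring map $\Sph_\kappa^{hC_p}\to\Sph_\kappa^{tC_p}\simeq\Sph_\kappa$ induces a map $\Phi\colon\tau_{\geq0}(g^{BC_p})\to g$ with the following properties.
\begin{enumerate}
\item It is a retraction of the constant map $g\to\tau_{\geq 0}(g^{BC_p})$.
\item It is equivariant for the self-equivalences of the space $BC_p$, acting trivially on the target. These include $\mathrm{Aut}(C_p)$ and the translation action of the group $BC_p$.
\item $\Phi\circ N\simeq F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\tau_{\geq0}((\gl R)^{BC_p})=\gl(R^{hC_p})$, and we let $\Phi$ be the $p$-completion of the induced map on units. Part (1) is clear. The $\E_\infty$-maps $R\to R^{hC_p}\to R^{tC_p}$ are natural in the space $BC_p$, and their composite is an equivalence for $R=\Sph_\kappa$. This gives (2).

On a suspension spectrum the Tate diagonal is induced by the diagonal of the space \cite[Lemma IV.3.1]{NS}. This identification is lax symmetric monoidal, because $\Sigma^\infty_+$ is the initial lax symmetric monoidal functor from spaces to spectra. Applying it to $\Sigma^\infty_+\mathrm{GL}_1R\to R$ shows that
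\[
\gl R\xrightarrow{N}\gl(R^{hC_p})\to\gl(R^{tC_p})
\]
is induced by the Tate-valued Frobenius. Now (3) follows from Recollection \ref{rec:segal}.
\end{proof}

\subsection{The rank filtration}
Let $\mathcal L_n$ be the nerve of the topological poset of decompositions of $\C^n$ into at least two nonzero orthogonal subspaces. The center $\T\subset U(n)$ acts trivially on it. Write $(-)^\diamond$ for unreduced suspension.

\begin{recollection}[Modified stable rank filtration \cite{AL10}; see also \cite{HO,HL}]\label{rec:rank}
Consider the graded $\E_\infty$-space $\coprod_n BU(n)$. Let $A_n$ be the group completion of the graded $\E_\infty$-space freely generated by its truncation to ranks $\leq n$. Then $A_0=0$ and $\operatorname{colim}A_n=ku$, and there are pushout squares of spectra
\begin{equation}\label{eq:pushout}
\begin{array}{ccc}
\Sigma^\infty_+(\mathcal L_n)_{hU(n)}&\longrightarrow&\Sigma^\infty_+BU(n)\\
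\downarrow&&\downarrow\\
A_{n-1}&\longrightarrow&A_n .
\end{array}
\end{equation}
The left map sends a decomposition to the sum of its pieces. Thus $A_n/A_{n-1}\simeq\Sigma^\infty(\mathcal L_n^\diamond)_{hU(n)}$, and $A_1=B\T_+\to ku$ is the usual ring map.

The construction is functorial in the graded $\E_\infty$-space. So the action of $B\T$ by tensoring with lines passes to the $A_n$ and to \eqref{eq:pushout}. On the top row it is the action induced by the center of $U(n)$.
\end{recollection}

\begin{recollection}[Heisenberg groups]\label{rec:AL}
Let $\Gamma_s\subset U(p^s)$ be generated by the scalars together with the operators of translation and of multiplication by characters on $\C[\F_p^s]$. It is a central extension
\[
1\to\T\to\Gamma_s\to V_s\to1,\qquad V_s=\F_p^{2s},
\]
whose commutator pairing is a symplectic form. Its normalizer $\widetilde\Gamma_s$ in $U(p^s)$ satisfies $\widetilde\Gamma_s/\Gamma_s=\Sp(V_s)$. In particular $\Gamma_0=\T$.

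Let $\mathcal B_s$ be the building of nonzero isotropic subspaces of $V_s$. Sending a subspace to the eigenspace decomposition of its preimage in $\Gamma_s$ defines a $\widetilde\Gamma_s$-map $\mathcal B_s\to\mathcal L_{p^s}$. Arone and Arone--Lesh (\cite{Aro}, \cite[\S\S9--10]{AL07}) prove the following.
\begin{itemize}
\item If $n$ is not a power of $p$, then $\mathcal L_n^\diamond$ is mod $p$ acyclic.
\item The map $(\mathcal B_s^\diamond)_{h\widetilde\Gamma_s}\to(\mathcal L_{p^s}^\diamond)_{hU(p^s)}$ is a mod $p$ homology equivalence.
\end{itemize}
The second statement is often given after smashing with $S^{\C^{p^s}}$. The two forms are equivalent by the Thom isomorphism.
\end{recollection}

\begin{recollection}[Steinberg modules \cite{Hum,DM}]\label{rec:St}
The spectrum $\Sigma^\infty\mathcal B_s^\diamond$ is a wedge of $s$-spheres. Its homology $\St_s=\widetilde H_s(\mathcal B_s^\diamond;\Z_p)$ is a projective $\Z_p[\Sp(V_s)]$-module of rank $p^{s^2}$, and $\St_s/p$ is simple and self-dual.

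Let $I\subset V_s$ be isotropic of dimension $i$. The coinvariants of $\St_s$ under the unipotent radical of the stabilizer of $I$ are $\St(\mathrm{GL}(I))\otimes\St_{s-i}$, as a module over $\mathrm{GL}(I)\times\Sp(I^\perp/I)$. The $\mathrm{GL}(I)$-coinvariants of $\St(\mathrm{GL}(I))$ are $\Z_p$ for $i\leq1$ and zero for $i\geq2$. These last two statements are standard for characters, and they hold over $\Z_p$ because all the modules involved are projective.
\end{recollection}

\section{Primitive maps}\label{sec:prim}

\subsection{Preliminaries}
The following lemma and its proof are due to Carmeli \cite{Car}. We include the argument because we need it one degree below zero.

\begin{lemma}\label{lem:carmeli}
Let $n\geq0$, and let $Z$ be an $n$-connective spectrum with $\bigoplus_j\pi_jZ$ finitely generated. Then $\pi_i\map(Z,g)=0$ for $i\geq-1-n$.
\end{lemma}

\begin{proof}
By induction on the Postnikov tower it suffices to treat $Z=H\Z$ and $n=0$. Since $\tau_{\geq0}(H\Z^{BC_p})=H\Z$, the map $N$ for $H\Z$ is $p$ times the constant map $c$. By naturality, any $x\colon\Sigma^{i+1}H\Z\to\Sigma g$ with $i\geq-1$ satisfies $Nx\simeq p\cdot cx$ as maps to $(\Sigma g)^{BC_p}$.

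Both sides lift to the $1$-connective cover $\Sigma\tau_{\geq0}(g^{BC_p})$. Such lifts are unique because the source is connective. Applying $\Sigma\Phi$ gives $Fx=px$. Since $F$ is an automorphism, $p$ acts invertibly on $\pi_i\map(H\Z,g)$. This group is derived $p$-complete, so it vanishes.
\end{proof}

\begin{cor}\label{cor:periodic}
The map $\beta\colon\pi_iM\to\pi_{i+2}M$ is an isomorphism for $i\geq0$.
\end{cor}

\begin{proof}
Apply $\map(-,g)$ to the cofiber sequence $\Sigma^2ku\to ku\to H\Z$.
\end{proof}

\subsection{Definition and properties}

\begin{construction}\label{cons:prim}
Let $g'$ be the fiber of $\Phi$. By Lemma \ref{lem:Phi}, there is a splitting $\tau_{\geq0}(g^{BC_p})\simeq g\oplus g'$ of spectra with $BC_p$-action, where the action on $g$ is trivial. For a connective spectrum $X$ with $BC_p$-action, define
\[
\Prim(X)=\map(X,g')^{hBC_p}.
\]
The spectrum $g^{BC_p}$ is coinduced, so $\map(X,g^{BC_p})^{hBC_p}\simeq\map(X,g)$. We obtain a natural splitting
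\begin{equation}\label{eq:split}
\hom(X,g)\simeq\hom(X_{hBC_p},g)\oplus\tau_{\geq0}\Prim(X).
\end{equation}
Maps in the second summand will be called \emph{primitive}.
\end{construction}

\begin{obs}\label{obs:m}
Let $m\colon X\otimes BC_{p+}\to X$ be the action. The equivariant map $X\to g^{BC_p}$ corresponding to $x\colon X\to g$ is adjoint to $x\circ m$. Hence the composite
\[
\tau_{\geq0}\Prim(X)\to\hom(X,g)\xrightarrow{m^*}\hom(X\otimes BC_{p+},g)\xrightarrow{\Phi}\hom(X,g)
\]
is null, naturally in $X$. Informally, if $x$ is primitive and $\chi$ is the standard character of $C_p$, then $x(V\otimes\chi)$ has trivial geometric fixed points.
\end{obs}

We let $BC_p\subset B\T$ act on $ku$ by tensoring with lines. This action is $ku$-linear.

\begin{prop}\label{prop:allprim}
Every map out of $ku$ is primitive. That is, $\tau_{\geq0}\Prim(ku)\simeq\tau_{\geq0}M$.
\end{prop}

\begin{proof}
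By Corollary \ref{cor:periodic}, the $KU$-module $\widetilde M=(\tau_{\geq0}M)[\beta^{-1}]$ has connective cover $\tau_{\geq0}M$. It is $p$-complete, since its homotopy groups are derived $p$-complete. As $ku_{hBC_p}$ is a connective $ku$-module, we get
\[
\hom(ku_{hBC_p},g)\simeq\hom_{ku}(ku_{hBC_p},M)\simeq\hom_{KU}(KU_{hBC_p},\widetilde M).
\]
Now $KU_{hBC_p}=KU\otimes_{KU[BC_p]}KU$, where the two augmentations are given by the trivial character and by $\chi$. After $p$-completion, $KU[BC_p]$ is a product of copies of $KU_p$ indexed by the characters of $C_p$, and the two augmentations are different projections. So $KU_{hBC_p}$ is $p$-adically trivial. The claim follows from \eqref{eq:split}.
\end{proof}

\begin{cor}\label{cor:galois}
The Frobenius $F$ acts as the identity on $\pi_iM_\kappa$ for $i\geq0$. If $\kappa$ is algebraically closed, there are short exact sequences
\[
0\to\pi_{i+1}M_\kappa\to\pi_iM_{\F_p}\to\pi_iM_\kappa\to0\qquad(i\geq0).
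\]
\end{cor}

\begin{proof}
The map $\tr\colon ku\otimes BC_{p+}\to ku$ is $ku$-linear and corresponds to the regular representation $\sum_j\chi^j\in ku^0(BC_p)$. So $\tr=\sum_{j=0}^{p-1}m_j$, where $m_j$ tensors with $\chi^j$. For $x\in\pi_iM_\kappa$, Lemma \ref{lem:Phi}(3) gives
\[
Fx=\Phi(x\circ\tr)=\sum_j\Phi(x\circ m_j).
\]
The term with $j=0$ is $x$. The term with $j=1$ vanishes by Proposition \ref{prop:allprim} and Observation \ref{obs:m}. The remaining terms vanish because $\Phi$ is $\mathrm{Aut}(C_p)$-invariant.

If $\kappa$ is algebraically closed, then $F-1$ is surjective on $\pi_*g_\kappa$ with kernel $\pi_*g_{\F_p}$. Thus $M_{\F_p}$ is the fiber of $F-1$ on $M_\kappa$.
\end{proof}

\section{Computing maps from $ku$ to the units}\label{sec:comp}
Until the proof of Theorem \ref{thm:main} we take $\kappa=\F_p$. Put
\[
T_s=\Prim(A_{p^s}),\qquad N_s=\Prim(A_{p^s}/A_{p^s-1}).
\]
Since $g'$ is $p$-complete, Recollections \ref{rec:rank} and \ref{rec:AL} give $T_0=N_0$ and fiber sequences $N_s\to T_s\to T_{s-1}$. By Proposition \ref{prop:allprim}, $\pi_iM=\pi_i\lim_sT_s$ for $i\geq0$.

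\subsection{The primitive cohomotopy of Heisenberg groups}
For a compact Lie group $G$ with central subgroup $C_p$, let
\[
Q(G)=\big((\Sph_p)_{hC_p}\big)^{h(G/C_p)}.
\]
This is the fiber of the split surjective ring map $\Sph_p^{hG}\to(\Sph_p^{tC_p})^{h(G/C_p)}$.

\begin{obs}\label{obs:additive}
The group $BC_p$ acts on $BG$ with homotopy orbits $B(G/C_p)$. Hence $\tau_{\geq0}\Prim(BG_+)$ is the $p$-completed fiber of the map that this ring map induces on units. Translating by $1$, we obtain natural isomorphisms $\pi_j\Prim(BG_+)\cong\pi_jQ(G)$ for $j\geq1$. We also see that $\pi_0\Prim(BG_+)=0$ whenever $\pi_0Q(G)=0$.
\end{obs}

Write $\Pi_s(j)=\pi_j(\Sigma^\infty_+B\Gamma_s)^\wedge_p$. Inner automorphisms act trivially on this group. The automorphisms of $\Gamma_s$ that fix $\T$ and $V_s$ are inner, so the automorphisms fixing $\T$ act on $\Pi_s(j)$ through $\Sp(V_s)$.

\begin{prop}\label{prop:segalGamma}
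The $\Sp(V_s)$-module $\pi_jQ(\Gamma_s)$ has a filtration, indexed by $0\leq i\leq s$, whose $i$-th quotient is
\[
\bigoplus_{I}\Pi_{s-i}(j-1).
\]
The sum runs over the isotropic subspaces $I\subset V_s$ of dimension $i$, and the stabilizer of $I$ acts on its summand through $\Sp(I^\perp/I)$.

For $s=1$, let $H\subset\Gamma_1$ be a subgroup of order $p$ lifting a line $I$. Then the projection to the summand indexed by $I$ is restriction to $\T\times H$ followed by $\Sph_p^{h(\T\times H)}\to(\Sph_p^{tH})^{h\T}\simeq\Sph_p^{h\T}$. It lands in the summand $\pi_jQ(\T)$.
\end{prop}

\begin{proof}
Write $\Gamma=\Gamma_s$. Let $\mathcal F$ be the family of closed subgroups $H\subset\Gamma$ with $H\cap\T=1$, and let $X=\Sigma^\infty_+E\mathcal F$, a genuine $\Gamma$-spectrum.

\emph{Step 1: the isotropy filtration.} A subgroup $H\in\mathcal F$ maps isomorphically onto an isotropic subspace $I$. Conversely, the preimage of an isotropic $I$ is abelian, so it splits over $I$ because $\T$ is divisible. The splittings form a torsor under $\Hom(I,\T)$. They are all conjugate, since the commutator pairing is nondegenerate. The normalizer of $H$ is the preimage of $I^\perp$. So the Weyl group $W_H$ is an extension of $I^\perp/I$ by $\T$, isomorphic to $\Gamma_{s-\dim I}$, and its adjoint representation is trivial of dimension one.

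Filter $\mathcal F$ by the order of $H$. For any genuine $\Gamma$-spectrum $Z$, this gives a finite filtration of $(X\otimes Z)^\Gamma$ whose quotients are sums of the spectra $\Sigma(\Phi^HZ)_{hW_H}$ over conjugacy classes of subgroups \cite[Chapter V]{LMS}. When $Z$ is the sphere, the filtration splits by tom Dieck's theorem. So $\pi_j(X^\Gamma)^\wedge_p$ has a filtration as in the statement, natural for automorphisms of $\Gamma$ that fix $\T$. For $s=1$, the projection to the summand of $H$ is given by $H$-geometric fixed points, since $(E\mathcal F)^H=EW_H$.

It remains to show that the natural map
\[
c_\Gamma\colon X^\Gamma\to(X^{C_p})^{h(\Gamma/C_p)}=(\Sph_{hC_p})^{h(\Gamma/C_p)}
\]
is a $p$-adic equivalence.

\emph{Step 2: finite subgroups.} For $k\geq2$, the power map $\gamma\mapsto\gamma^{p^k}$ is a surjective character $\lambda_k\colon\Gamma\to\T$. Its kernel $K_k$ is a finite $p$-group containing $C_p$ and every member of $\mathcal F$. The subgroups of $K_k$ in $\mathcal F$ are those that do not contain $C_p$. So $X^{K_k}$ is the fiber of the geometric fixed point map $\Sph^{K_k}\to\Sph^{K_k/C_p}$. The Segal conjecture for $K_k$, $K_k/C_p$ and $C_p$ identifies this map, $p$-adically, with $\Sph^{hK_k}\to(\Sph^{tC_p})^{h(K_k/C_p)}$. Thus $c_{K_k}$ is a $p$-adic equivalence.

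\emph{Step 3: passage to the limit.} The orbit $\Gamma/K_k$ is the unit circle in $\lambda_k$. So the fiber of restriction from $\Gamma$ to $K_k$ is computed by mapping out of $S^{\lambda_k}$, on both sides of $c_\Gamma$. The transition maps $S^{\lambda_k}\to S^{\lambda_{k+1}}$ have degree $p$.

On the target side, the limit of these fibers vanishes after $p$-completion, because the underlying spectrum of $\operatorname{colim}_k S^{\lambda_k}$ is $\Sigma^2\Sph[1/p]$. On the source side the fiber is $(X\otimes S^{-\lambda_k})^\Gamma$. Every $H\in\mathcal F$ acts trivially on $\lambda_k$, so by Step 1 this fiber has a finite filtration with quotients $\Sigma(S^{-\lambda_k})_{hW_H}$. The homotopy orbit spectral sequence shows that, as $k$ varies, each mod $p$ homotopy group of such a quotient is pro-zero. Hence $c_\Gamma$ is $p$-adically the limit of the maps $c_{K_k}$.
\end{proof}

\subsection{The layers}
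Put $D_s(j)=\Hom_{\Sp(V_s)}(\St_s,\Pi_s(j))$. For $s=0$ these are the $p$-complete stable homotopy groups of $\C P^\infty_+$:
\begin{equation}\label{eq:D0}
D_0(0)=\Z_p,\qquad D_0(1)=\Z_p/2,\qquad D_0(2)=\Z_p\oplus\Z_p/2 .
\end{equation}

\begin{prop}\label{prop:layers}
We have $\pi_iN_0=D_0(i-1)$ for $i\geq0$. For $s\geq1$ and $i\geq1-s$ there is a short exact sequence
\[
0\to D_s(i+s-1)\to\pi_iN_s\xrightarrow{\ t\ }D_{s-1}(i+s-1)\to0 .
\]
\end{prop}

\begin{proof}
The first claim is the case $s=0$ of Proposition \ref{prop:segalGamma}, together with Observation \ref{obs:additive}.

The equivalence of Recollection \ref{rec:AL} respects the action of $BC_p$, and $\Gamma_s$ acts trivially on $\mathcal B_s$. Therefore
\[
N_s\simeq\map\big(\mathcal B_s^\diamond,\Prim(B\Gamma_{s+})\big)^{h\Sp(V_s)} .
\]
Since $\St_s$ is projective, the homotopy fixed point spectral sequence is concentrated on the zero line. For $i+s\geq1$ we conclude that
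\begin{equation}\label{eq:Ns}
\pi_iN_s=\Hom_{\Sp(V_s)}\big(\St_s,\pi_{i+s}Q(\Gamma_s)\big).
\end{equation}
Now apply the exact functor $\Hom_{\Sp(V_s)}(\St_s,-)$ to the filtration of Proposition \ref{prop:segalGamma}. The group $\Sp(V_s)$ acts transitively on the isotropic subspaces of each dimension. By Frobenius reciprocity and Recollection \ref{rec:St}, the subspaces of dimension $0$ contribute $D_s$, those of dimension $1$ contribute $D_{s-1}$, and the others contribute nothing.
\end{proof}

\begin{lemma}\label{lem:conn}
Let $s\geq1$.
\begin{enumerate}
\item $D_s(j)=0$ for $j\leq s^2-2s$.
\item If $(p,s)\neq(2,1)$, then $D_s(j)=0$ for $j\leq s+1$.
\item If $p=2$, then $D_1(0)=0$, $D_1(1)=\Z/2$, and $D_1(2)$ has order at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
An idempotent for $\St_s$ splits off from $(\Sigma^\infty_+B\Gamma_s)^\wedge_p$ a connective summand $Z$ of finite type with $\pi_jZ=D_s(j)$. The dimension of $H^j(Z;\F_p)$ is the multiplicity of $\St_s/p$ as a composition factor of $H^j(B\Gamma_s;\F_p)$.

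Consider the Serre spectral sequence of $B\T\to B\Gamma_s\to BV_s$. It shows that each composition factor of $H^j(B\Gamma_s;\F_p)$ occurs in $H^{l}(BV_s;\F_p)$ for some $l\leq j$. The latter has dimension $\binom{l+2s-1}{l}<2^{l+2s}$, whereas $\St_s/p$ has dimension $p^{s^2}$. With the Hurewicz theorem, this proves (1).

For (2), let $l\leq s+1$, so that the dimension is at most $\binom{3s}{s+1}$. If $s\geq3$, this is less than $2^{3s}\leq p^{s^2}$. If $s=2$ and $p$ is odd, it is $20<p^4$. If $s=1$ and $p$ is odd, every composition factor has dimension at most $2<p$. There remains $(p,s)=(2,2)$, where $\St_2/2$ has dimension $16$. For $l\leq2$ the dimension is at most $10$. For $l=3$, the module $\mathrm{Sym}^3V_2^*$ is an extension of $\Lambda^3V_2^*$ by $V_2^*\otimes V_2^*$, so its composition factors have dimension at most $6$.

For (3), we have $\St_1/2=V_1$. It occurs in $H^j(B\Gamma_1;\F_2)$ not at all for $j=0$, once for $j=1$, and at most once for $j=2$. Since $H_1(B\Gamma_1;\Z)=V_1$, we get $\pi_1Z=H_1(Z;\Z_2)=\Z/2$. This group accounts for the one class in $H^2(Z;\F_2)$, so $H_2(Z;\Z_2)=0$. Hence $\pi_2Z=\eta\cdot\pi_1Z$.
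\end{proof}

\begin{cor}\label{cor:table}
For each $i\geq0$ we have $\pi_iM=\pi_iT_s$ for all large $s$. Moreover $\pi_0N_0=0$, $\pi_1N_0=\Z_p$ and $\pi_0N_1=\Z_p$.
\begin{enumerate}
\item If $p$ is odd, then $\pi_1N_1=0$, and $\pi_{-1}N_s=\pi_0N_s=\pi_1N_s=0$ for $s\geq2$.
\item If $p=2$, then $\pi_{-1}N_s=\pi_0N_s=\pi_1N_s=0$ for $s\geq3$, and
\[
\pi_2N_0=\Z/2,\quad|\pi_1N_1|=4,\quad\pi_{-1}N_2=0,\quad\pi_0N_2=\Z/2,\quad|\pi_1N_2|\leq2 .
\]
\end{enumerate}
\end{cor}

\begin{proof}
Combine Proposition \ref{prop:layers}, Lemma \ref{lem:conn} and \eqref{eq:D0}. Part (1) of the lemma shows that the tower is eventually constant in each nonnegative degree.
\end{proof}

\subsection{A secondary operation at the prime $2$}
In this subsection $p=2$. We must show that the torsion in Corollary \ref{cor:table} cancels. Let
\[
R_i\subset\pi_iN_0
\]
be the image of $\pi_iM$ under restriction to $A_1$. Proposition \ref{prop:layers} gives surjections $t\colon\pi_iN_1\to D_0(i)=\pi_{i+1}N_0$ for $i\geq0$.

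\begin{prop}\label{prop:delta}
Let $i\geq0$ and $y\in\pi_iN_1$. If the image of $y$ in $\pi_iT_1$ lifts to $\pi_iM$, then $t(y)\in R_{i+1}$.
\end{prop}

\begin{proof}
For a connective spectrum $X$ with $BC_2$-action, let
\[
\theta_X=\tr-\mathrm{pr}-m\colon X\otimes BC_{2+}\to X,
\]
where $\mathrm{pr}$ is the projection and $m$ is the action. Consider the composite
\begin{equation}\label{eq:theta}
\tau_{\geq0}\Prim(X)\to\hom(X,g)\xrightarrow{\theta_X^*}\hom(X\otimes BC_{2+},g)\xrightarrow{\Phi}\hom(X,g).
\end{equation}
Since $F=\id$ on $\Sph_2$, the contributions of $\tr$ and $\mathrm{pr}$ cancel by Lemma \ref{lem:Phi}. The contribution of $m$ is null by Observation \ref{obs:m}. So \eqref{eq:theta} has a nullhomotopy that is natural in $X$.

Suppose given an equivariant map $u\colon X\to Z$ of connective spectra and a nullhomotopy $\nu$ of $u\circ\theta_X$. Then $\nu$ gives a second nullhomotopy of the composite of $u^*$ with \eqref{eq:theta}. The difference of the two is a map
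\[
\delta(u,\nu)\colon\tau_{\geq0}\Prim(Z)\to\Sigma^{-1}\hom(X,g),
\]
natural in the pair $(u,\nu)$. We use three such pairs.
\begin{itemize}
\item The identity of $ku$, with a nullhomotopy $\nu$ of $\theta_{ku}$. One exists because the regular representation of $C_2$ is $1+\chi$.
\item The inclusion $A_1\to A_2$, with the following nullhomotopy $\nu_1$. Let $H\subset U(2)$ be generated by the exchange of coordinates, and let $G=\T\times H\subset\Gamma_1$. The group $G$ fixes two points of $\mathcal L_2$: the decomposition $\ell_1$ into coordinate lines, and the decomposition $\ell_0$ into eigenlines of $H$. They define two maps $BG\to(\mathcal L_2)_{hU(2)}$ over $BU(2)$, whose composites to $A_1$ are $\tr$ and $\mathrm{pr}+m$. The pushout \eqref{eq:pushout} provides a homotopy $\nu_1$ between these in $A_2$.
\item The zero map $A_1\to A_2/A_1$, with the nullhomotopy induced by $\nu_1$. This is a map $\bar\nu\colon\Sigma BG_+\to A_2/A_1$. It is induced by the $G$-map $\{\ell_0,\ell_1\}^\diamond\to\mathcal L_2^\diamond$.
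\end{itemize}
The second pair maps to the third by construction. It also maps to the first, because $ku^{-1}(BG)=0$, so that nullhomotopies of a map $BG_+\to ku$ are unique up to homotopy. If $x\in\pi_iM$ lifts the image of $y$, naturality gives
\[
\delta(\id,\nu)(x)\big|_{A_1}=\delta(0,\bar\nu)(y),
\]
and $\delta(\id,\nu)(x)$ is an element of $\pi_{i+1}M$.

It remains to identify the right side. Up to sign it is $\Phi(\bar\nu^*y)$. The building $\mathcal B_1$ is the set of three lines in $V_1$. It contains $\ell_0$ and $\ell_1$, and $H$ lifts the line $\ell_0$. Regard $y$ as a homomorphism $\St_1\to\pi_{i+1}Q(\Gamma_1)$ by \eqref{eq:Ns}. Then $\bar\nu^*y$ is the restriction of $y(\ell_0-\ell_1)$ to $G$, up to sign. By the last part of Proposition \ref{prop:segalGamma}, applying $\Phi$ extracts the component indexed by $\ell_0$.

The permutation module $\Z_2[\mathcal B_1]$ is $\St_1\oplus\Z_2$. So an equivariant map $\St_1\to\Z_2[\mathcal B_1]\otimes D_0(i)$ has the form $v\mapsto v\otimes a$ for a unique $a\in D_0(i)$. For the map induced by $y$, this element is $t(y)$. It is also the $\ell_0$-component of the value at $\ell_0-\ell_1$. Hence $\delta(0,\bar\nu)(y)=\pm t(y)$.
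\end{proof}

\begin{lemma}\label{lem:R}
We have $R_2=0$ and $R_3\neq\pi_3N_0$.
\end{lemma}

\begin{proof}
The class $\beta$ is the image of a class in $\pi_2A_1$, and the restriction $M\to\map(A_1,g)$ is linear over the ring $A_1=B\T_+$. By Corollary \ref{cor:periodic}, $R_{i+2}$ is therefore a quotient of $R_i$ for $i\geq0$. Now $R_0\subset\pi_0N_0=0$, so $R_2=0$. Also $R_1\subset\Z_2$ is a cyclic $\Z_2$-module, and hence so is $R_3$. But $\pi_3N_0=\Z_2\oplus\Z/2$ is not cyclic.
\end{proof}

\subsection{Proof of main theorem}

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item If $\kappa$ is algebraically closed, the $ku_p$-linear map $ku_p\to\hom(bu,\bgl\Sph_\kappa)$ sending $1$ to $J$ is an equivalence.
\item The $ku_p$-module $\hom(bu,\bgl\Sph_p)$ is free on $J$ and a class $\epsilon$ of degree $1$.
\end{enumerate}
\end{theorem}

We deduce this from the following computation in degrees $0$ and $1$.

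\begin{prop}\label{prop:low}
For $\kappa=\F_p$ we have $\pi_0M\cong\Z_p$. Restriction to $A_1$ is an isomorphism $\pi_1M\cong\pi_1N_0=\Z_p$, and $J$ is a generator.
\end{prop}

\begin{proof}
Recall that $J$ maps $\pi_{2p-2}bu$ onto $\pi_{2p-3}\Sph_p=\Z/p$ \cite{Ada}. So $J$ is not divisible by $p$ in $\pi_1M$.

Suppose $p$ is odd. By Corollary \ref{cor:table}, $\pi_iM=\pi_iT_1$ for $i=0,1$, and there is an exact sequence
\[
0\to\pi_1M\to\pi_1N_0\to\pi_0N_1\to\pi_0M\to0 .
\]
The middle map is a homomorphism $\Z_p\to\Z_p$. Its kernel contains $J\neq0$, so it is zero. This proves the proposition for odd $p$.

Suppose $p=2$. By Corollary \ref{cor:table}, the map $\pi_iM\to\pi_iT_2$ is bijective for $i=0,1$ and surjective for $i=2$. Let $U$ be the fiber of $T_2\to T_0$. The fiber sequence $N_2\to U\to N_1$ gives an exact sequence
\[
\pi_2N_1\xrightarrow{d_2}\pi_1N_2\to\pi_1U\to\pi_1N_1\xrightarrow{d_1}\pi_0N_2\to\pi_0U\to\pi_0N_1\to0 .
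\]
For $i=1,2$, an element $y\in\ker d_i$ lifts to $\pi_iU$. Its image in $\pi_iT_1$ then lifts to $\pi_iT_2$, and hence to $\pi_iM$. So Proposition \ref{prop:delta} gives $t(\ker d_i)\subset R_{i+1}$.

Since $t$ is surjective, Lemma \ref{lem:R} shows that $d_1$ and $d_2$ are both nonzero. Their targets have order at most $2$, so both are surjective. As $|\pi_1N_1|=4$, we conclude that $\pi_1U\cong\Z/2$ and $\pi_0U\cong\Z_2$.

Now consider the exact sequence of $U\to T_2\to N_0$:
\[
\pi_2T_2\to\pi_2N_0\to\pi_1U\to\pi_1M\to\pi_1N_0\to\pi_0U\to\pi_0M\to0 .
\]
The first map has image $R_2=0$. So the second is an injection $\Z/2\to\Z/2$, and thus $\pi_1M\to\pi_1N_0$ is injective. The restriction of $J$ to the base point of $B\T$ is $\eta\in\pi_1\Sph_2$, which is not divisible by $2$. So $J$ maps to a generator of $\pi_1N_0$. It follows that $\pi_1M\cong\pi_1N_0$ and $\pi_0M\cong\pi_0U\cong\Z_2$.
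\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (2) follows from Proposition \ref{prop:low} and Corollary \ref{cor:periodic}. We take $\epsilon\in\pi_2M_{\F_p}$ to be $\beta$ times a generator of $\pi_0M_{\F_p}$.

For (1), Proposition \ref{prop:low} shows that $\pi_1M_{\F_p}$ injects into $\pi_1(\Sph_p^{B\T})$. This group injects into $\pi_1(\Sph_\kappa^{B\T})$, because $\Sph_p$ is a retract of $\Sph_\kappa$ as a spectrum. So $\pi_1M_{\F_p}\to\pi_1M_\kappa$ is injective. The exact sequence of Corollary \ref{cor:galois} with $i=1$ now gives $\pi_2M_\kappa=0$ and $\pi_1M_\kappa=\Z_p\cdot J$. Corollary \ref{cor:periodic} determines the remaining homotopy groups.
\end{proof}

\begin{rmk}
By Corollary \ref{cor:galois} with $i=2$, the class $\epsilon$ generates the image of $\pi_3M_{\overline\F_p}=\Z_p\cdot\beta J$ under the boundary map for $F-1$. In other words, it generates $H^1(\F_p;\pi_2ku_p)$.
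\end{rmk}

\section{Applications \& examples}\label{sec:app}

\subsection{The stable Adams conjecture}
Let $\iota\colon\Sigma^\infty B\T\to bu$ classify $L-1$, where $L$ is the tautological line bundle. For an integer $k$ prime to $p$, the Adams operation $\psi^k$ acts on $bu^\wedge_p$. Note that $[bu^\wedge_p,\bgl\Sph_p]=[bu,\bgl\Sph_p]$.

\begin{cor}\label{cor:adams}
The restriction $\iota^*\colon[bu,\bgl\Sph_p]\to[\Sigma^\infty B\T,\bgl\Sph_p]$ is injective. We have $J\circ\psi^k\simeq J$, and the homotopy classes of such homotopies form a torsor under $\Z_p\cdot\epsilon$. Over $\Sph_{\overline\F_p}$ there is exactly one such class.
\end{cor}

\begin{proof}
By Proposition \ref{prop:low}, a map out of $bu$ is detected by its restriction along $\Sigma^2A_1\to\Sigma^2ku=bu$. This map is $\iota$ precomposed with multiplication by the class $S^2\to\Sigma^\infty B\T$ in the ring $A_1$. So $\iota^*$ is injective.

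The $k$-th power map $S(L)\to S(L^{\otimes k})$ of circle bundles has degree $\pm k$ on fibers, so it is a fiberwise $p$-adic equivalence. Hence $\iota^*(J\psi^k)=\iota^*J$. The remaining claims follow from the values of $\pi_1$ in Theorem \ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:exotic}
We have $[bu,\gl\Sph_p]=\Z_p\cdot\epsilon$, and $\Omega^\infty\epsilon$ is null. Thus the $\E_\infty$-ring maps $\Sigma^\infty_+BU\to\Sph_p$ fall into a family of homotopy classes indexed by $\Z_p$, and all of them are homotopic as maps of spectra.
\end{cor}

\begin{proof}
The map $\epsilon$ is the restriction to $bu$ of a class in $\pi_0M$. That class vanishes on $A_1$, since $\pi_0N_0=0$. So $\epsilon\circ\iota$ is null. By Segal's theorem \cite{Seg}, $\Omega^\infty\iota$ has a section, and therefore $\Omega^\infty\epsilon$ is null. The last statement follows from the adjunction between $\Sigma^\infty_+\Omega^\infty$ and $\gl$.
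\end{proof}

\subsection{Real vector bundles}
From now on $p=2$. Let $J_\R\colon bo\to\bgl\Sph$ be the real $J$-homomorphism and $r\colon ku\to ko$ the realification, so that $J=J_\R\circ r$ on $bu$. Since $\kappa^\times$ has no $2$-torsion, we have $\hom(bo,\bgl\Sph_\kappa)=\hom(bo,\Sigma g_\kappa)$.

\begin{theorem}\label{thm:real}
If $\kappa$ is algebraically closed, the $ko_2$-linear map $ko_2\to\hom(bo,\bgl\Sph_\kappa)$ sending $1$ to $J_\R$ is an equivalence. Moreover $[bo,\bgl\Sph_2]=\Z_2\cdot J_\R\oplus\Z/2$, and the summand $\Z/2$ maps to zero in $[bo,\bgl\Sph_{\F_4}]$.
\end{theorem}

\begin{proof}
Let $\kappa$ be algebraically closed. Put $M^\R=\map(ko,g_\kappa)$, and let $b\in\pi_8ko$ be the Bott class. By Lemma \ref{lem:carmeli}, $b\colon\pi_iM^\R\to\pi_{i+8}M^\R$ is an isomorphism for $i\geq0$. By the same lemma, restriction along $b\colon\Sigma^8ko\to bo$ gives an equivalence
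\[
\hom(bo,\Sigma g_\kappa)\simeq\tau_{\geq0}\Sigma^{-7}M^\R .
\]
So we must show that the $ko$-linear map $f\colon\Sigma^7ko_2\to M^\R$ defined by $J_\R\circ b$ is an isomorphism on homotopy groups in degrees $\geq7$.

Apply $\map_{ko}(ku,-)$ to $f$. The target becomes $M_\kappa$. In nonnegative degrees, $\map_{ko}(ku,ko_2)$ is the free $ku_2$-module on $r$. The class $r$ is sent to $J_\R\circ b\circ r=\beta^3J$, since $b$ complexifies to $\beta^4$. By Theorem \ref{thm:main}, $\map_{ko}(ku,f)$ is an isomorphism in degrees $\geq7$.

Since $ku\simeq ko\otimes C\eta$, it follows that $\eta$ acts bijectively on the homotopy of the cofiber of $f$ in large degrees. But $\eta^3=0$ in $\pi_*ko$. So $f$ is an isomorphism in large degrees, and by $b$-periodicity in all degrees $\geq7$. This proves the first claim.

The generator $J_\R$ is defined over $\F_2$, so $F$ acts trivially on $\pi_*\hom(bo,\Sigma g_\kappa)$. The spectrum $g_{\F_{2^e}}$ is the fiber of $F^e-1$ on $g_\kappa$. We obtain exact sequences
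\[
0\to\pi_1ko_2\to[bo,\bgl\Sph_{\F_{2^e}}]\to\Z_2\cdot J_\R\to0,
\]
split by $J_\R$. The map from the sequence for $e=1$ to the sequence for $e=2$ acts on $\pi_1ko_2=\Z/2$ by $1+F=0$.
\end{proof}

\begin{cor}\label{cor:realadams}
For odd $k$, the maps $J_\R\circ\psi^k$ and $J_\R$ from $bo^\wedge_2$ to $\bgl\Sph_{\F_4}$ are homotopic.
\end{cor}

\begin{proof}
In $[bo,\bgl\Sph_2]$, write $J_\R\psi^k-J_\R=aJ_\R+z$ with $a\in\Z_2$ and $2z=0$. Precompose with $r$, which commutes with $\psi^k$. The left side becomes zero by Corollary \ref{cor:adams}. The group $[bu,\bgl\Sph_2]$ is free on $J$, so $a=0$. The class $z$ vanishes over $\F_4$ by Theorem \ref{thm:real}.
\end{proof}

\begin{rmk}
Madsen \cite{Mad} showed that at $p=2$ no solution $BSO\to G/O$ of the Adams conjecture is an $H$-map. So $z\neq0$ for $k=3$, and $z$ is the nonzero class in $H^1(\F_2;\pi_1ko)$. By Lemma \ref{lem:carmeli}, it stays nonzero on every connected cover of $bo$. Thus passing to covers never repairs the real stable Adams conjecture, whereas the quadratic extension $\Sph_2\to\Sph_{\F_4}$ does.
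\end{rmk}

\subsection{Normed Adams operations on Real bordism}
The $C_2$-spectrum $MU_\R$ is Borel \cite{HK}. Since $\Sph_{\F_4}$ is free of rank two over $\Sph_2$, the $C_2$-spectrum $(MU_\R\otimes\Sph_{\F_4})^\wedge_2$ is Borel as well.

\begin{cor}\label{cor:MUR}
For odd $k$, there is a $C_2$-$\E_\infty$ automorphism $\Psi^k$ of $(MU_\R\otimes\Sph_{\F_4})^\wedge_2$ over $\Sph_{\F_4}$ that acts by $k^n$ on the underlying $\pi_{2n}$.
\end{cor}

\begin{proof}
By \cite[Proposition 5.3]{Yang}, it suffices to construct an automorphism of the underlying $\E_\infty$-ring with $C_2$-action. That ring is the $2$-completed Thom spectrum of the $C_2$-equivariant map
\[
bu^\wedge_2\xrightarrow{\ r\ }bo^\wedge_2\xrightarrow{\ J_\R\ }\bgl\Sph_{\F_4},
\]
where $C_2$ acts by conjugation on the first term and trivially on the other two.

The equivariant map $r$ is obtained from $KU_2\to(KU_2)_{hC_2}\simeq KO_2$ by passing to covers. The action of $\Z_2^\times$ on $KU_2$ commutes with conjugation, so $r\psi^k\simeq\psi^kr$ equivariantly. With Corollary \ref{cor:realadams}, this makes $\psi^k$ an equivariant automorphism of $bu^\wedge_2$ over $\bgl\Sph_{\F_4}$. Let $\Psi^k$ be the induced automorphism of the Thom spectrum.

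Under the Thom isomorphism, $\Psi^k$ acts on homology as $\psi^k$ does on the homology of $BU$, which is by $k^n$ in degree $2n$. The homotopy groups of the Thom spectrum inject into its homology, so $\Psi^k$ acts by $k^n$ on $\pi_{2n}$.
\end{proof}

\end{document}
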